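\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\code}{\operatorname{code}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Predict}{\textnormal{\textsc{Predict}}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{On the complexity of predicting planetary motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
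\maketitle

\begin{abstract}
We prove that, for a fixed number $N$ of bodies, predicting the Newtonian
gravitational $N$-body problem in $\R^3$ is PSPACE-complete. The masses, the
initial state and the time $T$ are rational numbers written in binary, and the
answer is promised to survive a stated amount of noise. The hard instances are
planetary systems: a star and $N-1$ light planets, which stay close to Kepler
ellipses and run a universal machine step by step. A memory of $S$ bits costs
masses and tolerances of order $2^{-O(S)}$, and no additional body. The earlier
hardness result for $N$-body systems uses charged particles whose number grows
with the input. It follows that, unless $\mathrm{P}=\mathrm{PSPACE}$, Newton's
equations cannot be solved in time polynomial in the number of digits of the
data, of $T$ and of a bound on the solution.
\end{abstract}

\section{Introduction}

General algorithms for initial value problems follow the solution through time,
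and pay for all the time they cross. For a polynomial system $\dot y=p(y)$,
Bournez, Gra\c{c}a and Pouly \cite{BGP12} compute $y(T)$ to within $e^{-\mu}$ in
time polynomial in $\mu$, in $T$ and in a bound $Y$ on the solution. Pouly and
Gra\c{c}a \cite{PG16} later replaced $T$ and $Y$ by the length of the solution
curve. These costs are exponential in the number of digits of $T$. Some
equations allow much better: in the two-body problem, Kepler's equation gives the
position at time $T$ at a cost polynomial in $\log T$.

Other equations are as hard to predict as a computer. Suitable differential
equations capture polynomial time \cite{BGP17} and polynomial space
\cite{Kaw10,BGGP23,Bla26}. In these results, however, the right-hand side is
designed to compute. The same holds for the mechanical systems of
\cite{Moo90,Tao17,MR25}, where one designs a potential or a billiard table. Such
results do not tell us how hard it is to solve an equation handed to us by
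physics.

The oldest test case is the gravitational $N$-body problem. It is a polynomial
system once the inverse distances are added as variables, and it is the subject of
the paper of Smith \cite{Smi06} that preceded \cite{BGP12}. It has convergent
series solutions \cite{Wan91}, but no known shortcut to the distant future.
Whether it can carry out universal computation has been raised as an open problem
in \cite{CMP24} and \cite{GMP25}. There is little to design here: all forces are
attractive, nothing can be held in place or shielded, and there is no friction to
remove errors.

We show that a planetary system with a fixed number of bodies can nevertheless
run any computation that uses $S$ bits of memory, if the planets have masses of
order $2^{-O(S)}$. The initial data are computed in time polynomial in $S$,
without running the computation, and the simulation tolerates errors of order
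$2^{-O(S)}$ in the initial state and in the forces. Hence prediction is
PSPACE-hard. With this tolerance it also lies in PSPACE, so its complexity is
determined exactly. Hardness persists for a coarse question: at time $T$, is a given
planet still on its circular orbit, or far above escape speed?

The closest earlier result is that of Reif and Tate \cite{RT93}, who proved
PSPACE-hardness for systems of charged particles, with a number of particles that
grows with the input. We use gravity alone and a constant number of bodies.
Vasiliev and Pavlov \cite{VP17} derived a superpolynomial lower bound for three
bodies from the chaotic orbits of the Sitnikov problem. Their initial data are
arbitrary reals given by an oracle, and the bound reflects sensitivity to these
data. Our data are short rationals, and polynomially many digits determine the
answer. Garrido and Mart\'in \cite{GM26} approximate any symplectic embedding of
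the disc by a renormalized return map of a restricted $(n+1)$-body problem, with
$n$ and the masses chosen after the map and the precision. For a complexity bound we
need exponentially small errors over exponentially many returns, from data
computable in polynomial time, and we obtain them with all masses positive.

Our theorem has two limitations. The constant $N$ is large, and we have not
tried to evaluate it. Also, the masses depend on the amount of memory. We
therefore settle the question of \cite{CMP24,GMP25} in its space-bounded form
only, and we do not obtain Turing completeness for one choice of masses over
infinite time.

Several ingredients are classical. We use Hill's linearized equations, and we treat
a close encounter as an impulse, as in the encounter maps of planetary dynamics
\cite{DQT89}. The layout imitates a particle accelerator, in which a beam goes
round a ring of lenses \cite{CS58}. The use of two counters goes back to Minsky
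\cite{Min67}, and computations are made reversible by the tree traversal of
\cite{Sip80,LMT00}. The notion of robustness and the easy upper bound follow
\cite{AB01,BB24}.
\medskip

\noindent\textbf{Organization of the paper}\\
Section~\ref{sec:basics} defines the problem and proves the upper bound.
Section~\ref{sec:lens} introduces a family of rational maps of $\C^2$, which we
call lenses. Section~\ref{sec:planets} realizes lenses by planets, and
Section~\ref{sec:compute} shows how to compute with them.
Section~\ref{sec:main} combines the two. Section~\ref{sec:ext} turns the answer
into a macroscopic event.
\medskip

\noindent\textbf{Overview of the paper}\\
The whole memory is stored in one very light planet, the probe, whose orbit is
within about $\eps$ of a circle. Its radial and vertical oscillations, divided by
$\eps$, are described by two complex numbers $(u,v)$. Since Kepler orbits are
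closed, these numbers are nearly constant in free flight. The other planets have
masses of order $\eps^2$ and travel along two ellipses tangent to the circle. In
each revolution one of them passes the probe at a distance of order $\eps$. This
adds $\kappa/(v-a)$ to $u$ or subtracts $\kappa/(u-a)$ from $v$, where $\kappa>0$
and $a\in\C$ are ours to choose. All other effects vanish as a power of $\eps$.

We store two counters and a finite state in $(u,v)$. To test a counter we need a
kick that is large at one value and negligible at exponentially many others. The
obstacle is the sign of $\kappa$: the slowly decaying tails of attractive kicks
add up. We overcome it by showing that five attractive encounters imitate a
repulsive one. The tails can then be cancelled, and one step of a reversible
counter machine takes a bounded number of encounters. Near each configuration this
step is almost a translation, so errors grow linearly in time and need no
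correction.

\section{Notation and basic facts}\label{sec:basics}

We write $|\cdot|$ for the Euclidean norm, and $\|(u,v)\|=\max(|u|,|v|)$ on
$\C^2$. Let $K(x)=-x/|x|^3$ for $x\in\R^3\setminus\{0\}$; its derivative has norm
$2/|x|^3$. Newton's equations for masses $m_1,\dots,m_N>0$ are
\begin{equation}\label{eq:newton}
\ddot q_i=\sum_{j\ne i}m_jK(q_i-q_j),\qquad q_i\in\R^3 .
\end{equation}
The \emph{state} of a body is its position together with its velocity.

\begin{definition}
Given masses and an initial state, a \emph{$\delta$-solution} is a collision-free
curve $q:[0,T']\to\R^{3N}$, of class $C^1$ and piecewise $C^2$, such that each
initial position and velocity is within $\delta$ of the prescribed one, and the two
sides of each equation \eqref{eq:newton} differ by at most $\delta$.
\end{definition}

\begin{definition}
An instance of $\Predict_N$ consists of $N$ masses, a collision-free initial
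state, and numbers $T,\delta>0$, all rational and written in binary. Let $z$ be
the third coordinate of $q_2-q_1$. It is promised that:
\begin{itemize}
\item[(P1)] along every $\delta$-solution with $T'\le T$, all mutual distances
are at least $\delta$;
\item[(P2)] either all $\delta$-solutions on $[0,T]$ have $z(T)\ge\delta$, or they
all have $z(T)\le-\delta$.
\end{itemize}
The problem is to decide which case of (P2) holds.
\end{definition}

By (P1), the exact solution exists on $[0,T]$. The promise only makes a
lower bound stronger, and it gives the following upper bound.

\begin{lemma}\label{lem:upper}
$\Predict_N$ can be solved in polynomial space.
\end{lemma}

\begin{proof}
Let $m$ be the total mass and
$V=\max_i|\dot q_i(0)|+T(m\delta^{-2}+\delta)$. Choose a step $\Delta=T/2^k$, with
$k$ polynomial in the input size, such that
$V\Delta\le\min(\delta/4,\delta^4/(64m))$. Start from the given state. During each
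step, give each body a constant acceleration in $(\delta/4)\Z^3$, within
$\delta/2$ of its Newtonian acceleration at the start of the step.

Suppose that the curve is a $\delta$-solution up to the start of a step. By (P1),
speeds are at most $V$ until the end of this step. So each body moves by at most
$V\Delta$, distances remain at least $\delta/2$, and the Newtonian accelerations
change by at most $32mV\Delta/\delta^3\le\delta/2$. By induction, the curve is a
$\delta$-solution on $[0,T]$, and its endpoint gives the answer. Its states at the
times $j\Delta$ are exponentially bounded rationals with a common denominator of
polynomial length, and only the current one is stored.
\end{proof}

We need two facts of mechanics. The first says that errors grow only linearly
along a Kepler ellipse. Let $\mathcal E$ be the open set of states with negative
energy and nonzero angular momentum for the Kepler problem $\ddot x=K(x)$.

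\begin{lemma}\label{lem:kepler}
For every compact $\mathcal C\subset\mathcal E$ there is a constant $C$ with the
following property. Let $\hat y$ be a Kepler orbit through a state of
$\mathcal C$, let $y=(x,\dot x)$ satisfy $\ddot x=K(x)+g$ on $[0,t]$, and let
$r=|y(0)-\hat y(0)|+\int_0^t|g|$. If $C^2(1+t)r\le1$, then
$|y(t)-\hat y(t)|\le C(1+t)r$.
\end{lemma}

\begin{proof}
The Kepler flow $\varphi_s$ on $\mathcal E$ is periodic, with a smooth period
$\Pi(y)$. So we may assume that $\mathcal C$ is invariant. Let
$\mathcal C'\subset\mathcal E$ be a compact neighbourhood of it. Differentiating
$\varphi_s(y)=\varphi_{s-n\Pi(y)}(y)$, with the integer $n$ chosen so that
$s-n\Pi(y)$ is bounded, gives $\|D\varphi_s\|\le C(1+|s|)$ on $\mathcal C'$.
Increase $C$ so that $\mathcal C'$ contains the $2/C$-neighbourhood of
$\mathcal C$. As long as $y$ stays in $\mathcal C'$, the identity
\[
y(t)-\varphi_t(y(0))=\int_0^tD\varphi_{t-s}(y(s))\,(0,g(s))\,ds
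\]
gives the stated bound. This bound is at most $1/C$, so $y$ does stay in
$\mathcal C'$.
\end{proof}

The second fact gives the impulse of a straight flyby.

\begin{lemma}\label{lem:flyby}
Let $D_0(t)=d+tw$ with $d,w\in\R^3$ and $w\ne0$. Suppose that the component
$d^\perp$ of $d$ orthogonal to $w$ is nonzero. Then
\[
\int_\R\frac{dt}{|D_0|^2}=\frac{\pi}{|w|\,|d^\perp|},\qquad
\int_\R K(D_0)\,dt=-\frac{2\,d^\perp}{|w|\,|d^\perp|^2}.
\]
If $|D-D_0|\le\eta|d^\perp|$ with $\eta\le1/4$, then
$|K(D)-K(D_0)|\le5\eta|D_0|^{-2}$.
\end{lemma}

\begin{proof}
The integrals are elementary. For the last claim, every point of the segment from
$D_0$ to $D$ has norm at least $\frac34|D_0|$, and $2(4/3)^3<5$.
\end{proof}

\section{Lens maps}\label{sec:lens}

\begin{definition}
A \emph{lens} with \emph{strength} $\kappa\in\R\setminus\{0\}$ and \emph{centre}
$a\in\C$ is one of the following two rational maps of $\C^2$:
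\[
\text{outer: }(u,v)\mapsto\Big(u,\;v-\frac{\kappa}{u-a}\Big),\qquad
\text{inner: }(u,v)\mapsto\Big(u+\frac{\kappa}{v-a},\;v\Big).
\]
It is \emph{attractive} if $\kappa>0$ and \emph{repulsive} otherwise. Let
$\Lambda\ge2$. The lens is \emph{bounded by} $\Lambda$ if
$|\kappa|,|a|\le\Lambda$. A point $P$ is \emph{$\Lambda$-safe} for the lens if
$\|P\|\le\Lambda$ and the denominator has modulus at least $1/\Lambda$ at $P$. It
is $\Lambda$-safe for a sequence $\ell_0,\dots,\ell_{G-1}$ if
$\ell_{k-1}\circ\dots\circ\ell_0(P)$ is $\Lambda$-safe for $\ell_k$ for all
$0\le k<G$.
\end{definition}

Along a safe orbit of bounded length, errors are amplified only polynomially.

\begin{lemma}\label{lem:pseudo}
Let $\ell_0,\dots,\ell_{G-1}$ be bounded by $\Lambda$, and let $P_0$ be
$\Lambda$-safe for this sequence. Let $k\le G$ and $\nu\le(2\Lambda)^{-3G-1}$, and
suppose that $\|P_{i+1}-\ell_i(P_i)\|\le\nu$ for $0\le i<k$. Then
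\[
\|P_k-\ell_{k-1}\circ\dots\circ\ell_0(P_0)\|\le(2\Lambda)^{3k}\nu ,
\]
and if $k<G$, the point $P_k$ is $2\Lambda$-safe for $\ell_k$.
\end{lemma}

\begin{proof}
In the ball of radius $1/(2\Lambda)$ around a $\Lambda$-safe point, all points are
$2\Lambda$-safe and the lens has Lipschitz constant at most $1+4\Lambda^3$. The
claim follows by induction, because $2+4\Lambda^3\le(2\Lambda)^3$ and
$(2\Lambda)^{3k}\nu\le1/(2\Lambda)$.
\end{proof}

Planets will only provide attractive lenses. The next lemma shows that this is no
restriction.

\begin{lemma}\label{lem:repulsive}
Let $\ell$ be a repulsive lens bounded by $\Lambda$, and let $L\ge\Lambda^{10}$.
There is a sequence of five attractive lenses, bounded by $2L$, with the following
property. Every $P$ that is $\Lambda$-safe for $\ell$ is $L^2$-safe for the
sequence, and its image under the sequence is within $\Lambda^8/L$ of $\ell(P)$.
\end{lemma}

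\begin{proof}
The change of coordinates $(u,v)\mapsto(v,-u)$ exchanges inner and outer lenses.
It preserves strengths, and centres up to sign. So we may assume that $\ell$ is
outer, with strength $\kappa$ and centre $a$.

Put $U=u-a$ and $W=Uv$. An outer lens with centre $a$ and strength $s$ fixes $U$
and replaces $W$ by $W-s$. An inner lens with centre $0$ and strength $s$ replaces
$W$ by $W+s$ and multiplies $U$ by $(W+s)/W$. Apply such lenses in the order
\[
\text{outer }L,\quad\text{inner }2L,\quad\text{outer }2L,\quad
\text{inner }2L,\quad\text{outer }L+\kappa .
\]
All five strengths are positive. The second coordinate of $(U,W)$ becomes in turn
$W-L$, $W+L$, $W-L$, $W+L$ and $W-\kappa$, and each inner lens multiplies $U$ by
$\chi=(W+L)/(W-L)$. The image of $P$ is therefore
\[
\big(a+\chi^2U,\ \chi^{-2}(v-\kappa/U)\big).
\]
Initially $1/\Lambda\le|U|\le2\Lambda$ and $|W|\le2\Lambda^2\le2^{-7}L$. Hence
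$|\chi^{\pm2}-1|\le9\Lambda^2/L$. Since $|v-\kappa/U|\le\Lambda+\Lambda^2$, the
image is within $14\Lambda^4/L\le\Lambda^8/L$ of $\ell(P)$. At the four
intermediate points we have $1/(2\Lambda)\le|u-a|\le4\Lambda$ and
$L/(8\Lambda)\le|v|\le4\Lambda L$, so these points are $L^2$-safe.
\end{proof}

\begin{corollary}\label{cor:attractive}
Consider a sequence of $G$ lenses bounded by $\Lambda$. Let
$0<\eta\le1/(2\Lambda)$ and $L=(2\Lambda)^{3G+8}/\eta$, and replace each repulsive
lens by the five lenses above. Every point that is $\Lambda$-safe for the old
sequence is $L^2$-safe for the new one, and its two images differ by at most
$\eta$.
\end{corollary}

\begin{proof}
Apply alternately Lemma~\ref{lem:repulsive}, with $2\Lambda$ in place of
$\Lambda$, and Lemma~\ref{lem:pseudo}, with $\nu=(2\Lambda)^8/L$.
\end{proof}

\section{Planets as lenses}\label{sec:planets}

Fix $G\ge2$ and attractive lenses $\ell_0,\dots,\ell_{G-1}$, with strengths
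$\kappa_j$ and centres $a_j$. Put $\ell_{k+G}=\ell_k$. We build a system of $G+2$
bodies: a star, a probe, and planets numbered $0,\dots,G-1$. Positions relative to
the star are called heliocentric.

\paragraph{Reference orbits.}
We use the rotating frame
\[
\e_1(t)=(\cos t,\sin t,0),\qquad \e_2(t)=(-\sin t,\cos t,0),\qquad \e_3=(0,0,1).
\]
The reference orbit of the probe is the circular Kepler orbit $\e_1(t)$. Its
$k$-th \emph{revolution} is the interval $[2\pi k,2\pi k+2\pi]$. The encounter in
this revolution is scheduled at
\[
t_k=2\pi k+\pi\quad\text{if $\ell_k$ is outer},\qquad
t_k=2\pi k+3\pi/2\quad\text{if $\ell_k$ is inner}.
\]
Let $A_j=G^{2/3}$ if $\ell_j$ is outer, and $A_j=(G/(G+1))^{2/3}$ if it is inner.
Let $w_j=1-\sqrt{2-1/A_j}$, which is nonzero. The reference orbit of planet $j$ is
the Kepler orbit $\gamma_j$ with
\[
\gamma_j(t_j)=\e_1(t_j),\qquad\dot\gamma_j(t_j)=(1-w_j)\,\e_2(t_j).
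\]
Its semi-major axis is $A_j$. Thus the outer planets share an ellipse of period
$2\pi G$, which lies outside the unit circle and touches it only at $(-1,0,0)$. The
inner planets share an ellipse of period $2\pi G/(G+1)$, which lies inside the
circle and touches it only at $(0,-1,0)$.

\begin{lemma}\label{lem:sep}
There is $\rho>0$, depending only on $G$, such that for all $t$ and all $i\ne j$,
\[
|\gamma_j(t)|\ge\rho,\qquad|\gamma_i(t)-\gamma_j(t)|\ge\rho,\qquad
|\e_1(t)-\gamma_j(t)|\ge\rho\min\big(1,\operatorname{dist}(t,t_j+2\pi G\Z)\big).
\]
\end{lemma}

\begin{proof}
For either ellipse and $n\in\Z$, the number $2\pi n$ is a multiple of the period
exactly when $G$ divides $n$. Two planets on the same ellipse are shifted in time
by $2\pi(i-j)$, so they never meet, and the two ellipses are disjoint. If
$\gamma_j(t)=\e_1(t)$, then $t-t_j$ is a multiple both of $2\pi$ and of the
period, hence of $2\pi G$. At these times the relative speed is $|w_j|>0$. The
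bounds follow by compactness: all these orbits are $2\pi G$-periodic, and for given
$G$ there are finitely many arrangements of inner and outer lenses.
\end{proof}

\paragraph{Coordinates of the probe.}
Let $\eps>0$. Write the heliocentric position of the probe as $x=\e_1+\eps\xi$,
with $\xi=\xi_1\e_1+\xi_2\e_2+\xi_3\e_3$. Define $Z,u,v\in\C$ and $h\in\R$ by
\[
Z=\xi_3+\ii\,\xi_1=u\cos t+\bar v\sin t,\qquad
\dot Z=-u\sin t+\bar v\cos t,\qquad h=\dot\xi_2+2\xi_1 .
\]
The map $(\xi,\dot\xi)\mapsto(u,v,h,\xi_2)$ is a real linear isomorphism. It and
its inverse are bounded uniformly in $t$. Define $F=F_1\e_1+F_2\e_2+F_3\e_3$ by
\[
\ddot\xi=DK(\e_1)\xi+F .
\]
Since $DK(\e_1)\xi=3\xi_1\e_1-\xi$, in components these are Hill's equations
\[
\ddot\xi_1-2\dot\xi_2-3\xi_1=F_1,\qquad\ddot\xi_2+2\dot\xi_1=F_2,\qquad
\ddot\xi_3+\xi_3=F_3 .
\]
So $\ddot Z+Z=\Phi$, where $\Phi=F_3+\ii F_1+2\ii h$, and we obtain the exact
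identities
\begin{equation}\label{eq:hill}
\dot u=-\Phi\sin t,\qquad\dot v=\bar\Phi\cos t,\qquad\dot h=F_2,\qquad
\dot\xi_2=h-2\xi_1 .
\end{equation}

\paragraph{The system.}
For $\zeta\in\C$ let $[\zeta]_t=(\re\zeta)\,\e_3+(\im\zeta)\,\e_1(t)$. This
identifies $\C$ with the plane orthogonal to $\e_2(t)$. Put $b_j=-a_j$ if $\ell_j$
is outer, and $b_j=-\bar a_j$ if it is inner. Let $\hat\gamma_j$ be the Kepler
orbit which has the same energy as $\gamma_j$, and which at time $t_j$ is at
$\e_1(t_j)+\eps[b_j]_{t_j}$ and moves in the direction $\e_2(t_j)$. It has the same
period as $\gamma_j$.

Given $P\in\C^2$, the masses and the state at time $0$ are as follows.
\begin{itemize}
\item The star has mass $1$ and is at rest at the origin.
\item The probe has mass $\eps^4$, and $(u,v)=P$, $h=\xi_2=0$.
\item Planet $j$ has the state of $\hat\gamma_j$. Its mass $m_j$ is any positive
number within $\eps^3$ of $\frac12|w_j|\kappa_j\eps^2$.
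\end{itemize}

\begin{proposition}\label{prop:planets}
For every $G\ge2$ there is $c$ such that the following holds. Let the lenses be
bounded by $\Lambda\ge2$, let $\|P\|\le\Lambda$, and let $\eps\le\Lambda^{-c}$.
Consider an $\eps^2$-solution of the system on $[0,T']$, and let $P_k$ be the value
of $(u,v)$ at time $2\pi k$. Then $\|P_0-P\|\le\eps^{1/5}$.

Suppose that $k<\Lambda$, that $2\pi k\le T'$, and that $P_i$ is $\Lambda$-safe
for $\ell_i$ for all $i\le k$. Then, up to time $\min(T',2\pi k+2\pi)$:
\begin{itemize}
\item[(a)] all mutual distances are at least $\eps^2$, the state of the star is
within $\eps$ of $0$, and the heliocentric states of the other bodies are within
$\sqrt\eps$ of those of their reference orbits;
\item[(b)] $\|(u,v)-P_k\|\le\eps^{1/5}$ for $2\pi k\le t\le t_k-\sqrt\eps$;
\item[(c)] $\|(u,v)-\ell_k(P_k)\|\le\eps^{1/5}$ for $t\ge t_k+\sqrt\eps$.
\end{itemize}
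\end{proposition}

\begin{proof}
We write $O^*(X)$ for a quantity of norm at most $\Lambda^CX$, where $C$ depends
only on $G$. Constants in $O(\cdot)$ also depend only on $G$. We choose $c$ last,
so that each of the finitely many terms $O^*(\eps^\alpha)$ below is smaller than
any lower power of $\eps$ with which we compare it.

At time $0$ the errors on $u,v,h,\xi_2$ are $O(\eps)$, which proves the first
claim. By smooth dependence over one common period, the states of $\hat\gamma_j$
and $\gamma_j$ differ by $O^*(\eps)$ at all times. The heliocentric position $x_i$
of any body other than the star satisfies
\begin{equation}\label{eq:helio}
\ddot x_i=K(x_i)+\sum_{j\ne i}m_jK(x_i-x_j)+\sum_jm_jK(x_j)+O(\eps^2),
\end{equation}
where the sums run over the planets and the probe.

We work on the largest initial part of $[0,\min(T',2\pi k+2\pi)]$ on which, for
every planet $j$,
\begin{equation}\label{eq:boot}
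|x_j-\hat\gamma_j|\le\eps^{3/2},\qquad|x-x_j|\ge\frac{\eps}{4\Lambda},\qquad
|\xi|+|\dot\xi|\le\eps^{-1/4}.
\end{equation}
These inequalities are strict at time $0$. We shall see that they remain strict on
this part, which is therefore the whole interval.

\emph{Step 1: the planets and the star.} By Lemma~\ref{lem:sep}, the planets stay
at distance at least $\rho/2$ from each other and from the star. The probe
accelerates each of them by at most $16\Lambda^2\eps^2$. So
$\ddot x_j=K(x_j)+O^*(\eps^2)$. The interval has length $O^*(1)$, so by
Lemma~\ref{lem:kepler} the states of $x_j$ and $\hat\gamma_j$ differ by
$O^*(\eps^2)$. The acceleration of the star, and hence its state, is also
$O^*(\eps^2)$.

\emph{Step 2: induction on revolutions.} Consider revolution $i\le k$, and assume
that at its start
\begin{equation}\label{eq:ind}
|h|\le\eps^{1/4},\qquad|\xi_2|\le33\Lambda^3 .
\end{equation}
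We shall prove (b) and (c) for this revolution. We shall also prove that between
its two ends $h$ changes by at most $\eps^{1/3}$ and $\xi_2$ by at most
$32\Lambda^2$. Since $k<\Lambda$, summing these changes gives \eqref{eq:ind} at the
start of every revolution up to the $k$-th.

Let $j=i\bmod G$, and drop the index $j$ from $w_j,\kappa_j,a_j,b_j$. Put
$\theta=t_i$, $\theta^-=\theta-\sqrt\eps$, $I=[\theta^-,\theta+\sqrt\eps]$ and
$D=x-x_j$. During this revolution the other planets stay at distance at least
$\rho/2$ from the probe. Expand $K(\e_1+\eps\xi)$ in \eqref{eq:helio} and use
$\eps|\xi|^2\le\sqrt\eps$. This gives
\begin{equation}\label{eq:F}
F=\eps^{-1}m_jK(D)+O^*(\sqrt\eps),\qquad
\eps^{-1}m_j=\tfrac12|w|\kappa\eps+O(\eps^2).
\end{equation}

\emph{Step 3: outside the encounter.} For $t\notin I$, Lemma~\ref{lem:sep} and
\eqref{eq:boot} give $|D|\ge\frac\rho2\min(1,|t-\theta|)$. So the integral of $|F|$
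over the part of the revolution outside $I$ is $O^*(\sqrt\eps)$. By
\eqref{eq:hill} and \eqref{eq:ind}, up to time $\theta^-$ the variable $h$ changes
by $O^*(\sqrt\eps)$, and
\[
(u,v)=P_i+O^*(\eps^{1/4}),\qquad|\xi|+|\dot\xi|=O^*(1).
\]
This proves (b).

\emph{Step 4: the relative motion is almost straight.} The function
$\e_1-\gamma_j$ vanishes at $\theta$, and its derivative there is $w\e_2(\theta)$.
Its second derivative $K(\e_1)-K(\gamma_j)$ also vanishes at $\theta$. Hence on $I$,
\[
\e_1-\gamma_j=(t-\theta)w\,\e_2(\theta)+O(\eps^{3/2}),\qquad
\hat\gamma_j-\gamma_j=\eps[b]_\theta+O^*(\eps^{3/2}).
\]
With Step 1, this yields
\begin{equation}\label{eq:D}
D=D_0+\eps\big(\xi(t)-\xi(\theta^-)\big)+O^*(\eps^{3/2}),\qquad
D_0(t)=\eps\big(\xi(\theta^-)-[b]_\theta\big)+(t-\theta)w\,\e_2(\theta).
\end{equation}
Write the component of $D_0$ orthogonal to $\e_2(\theta)$ as $\eps[\zeta]_\theta$.
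The frame turns by $\sqrt\eps$ between $\theta^-$ and $\theta$, so
$\zeta=Z(\theta^-)-b+O^*(\sqrt\eps)$. With $P_i=(u_i,v_i)$, we get
\begin{equation}\label{eq:zeta}
\zeta=-(u_i-a)+O^*(\eps^{1/4})\ \ \text{(outer)},\qquad
\bar\zeta=-(v_i-a)+O^*(\eps^{1/4})\ \ \text{(inner)}.
\end{equation}
Since $P_i$ is safe, $|\zeta|\ge0.9/\Lambda$.

As long as $|\xi(t)-\xi(\theta^-)|\le0.1/\Lambda$, equation \eqref{eq:D} gives
$|D-D_0|\le\eps|\zeta|/4$. Then Lemma~\ref{lem:flyby} and \eqref{eq:F} give
$\int_{\theta^-}^t|F|=O^*(1)$. It follows that $\dot\xi=O^*(1)$, and so
$\xi(t)-\xi(\theta^-)=O^*(\sqrt\eps)$. The bound $0.1/\Lambda$ is therefore never
reached. On all of $I$ we have
\[
D=D_0+O^*(\eps^{3/2}),\qquad|D|\ge\frac{\eps}{2\Lambda},\qquad
|\xi|+|\dot\xi|=O^*(1),\qquad\int_I|F|=O^*(1).
\]

\emph{Step 5: the impulse.} Apply Lemma~\ref{lem:flyby} again, now with
$\eta=O^*(\sqrt\eps)$. Replacing $D$ by $D_0$ in \eqref{eq:F} changes $\int_IF$ by
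$O^*(\sqrt\eps)$. Outside $I$ we have $|D_0|\ge|w|\,|t-\theta|/2$, so extending the
integral of $\eps^{-1}m_jK(D_0)$ to $\R$ also costs $O^*(\sqrt\eps)$. Thus
\[
\int_IF\,dt=-\kappa\frac{[\zeta]_\theta}{|\zeta|^2}+O^*(\sqrt\eps)
=\big[-\kappa/\bar\zeta\,\big]_\theta+O^*(\sqrt\eps).
\]
On $I$ the frame, $\cos t$ and $\sin t$ vary by $O(\sqrt\eps)$, while $h$ and
$\int_I|F|$ are $O^*(1)$. By \eqref{eq:hill}, the changes across $I$ are
\[
\Delta u=\frac{\kappa\sin\theta}{\bar\zeta}+O^*(\sqrt\eps),\qquad
\Delta v=-\frac{\kappa\cos\theta}{\zeta}+O^*(\sqrt\eps),\qquad
\Delta h=O^*(\sqrt\eps).
\]
For an outer lens $(\cos\theta,\sin\theta)=(-1,0)$, and for an inner lens it is
$(0,-1)$. In both cases \eqref{eq:zeta} shows that
$(u,v)=\ell_i(P_i)+O^*(\eps^{1/4})$ at the end of $I$.

\emph{Step 6: the end of the revolution.} As in Step 3, this estimate and the bound
$|\xi|+|\dot\xi|=O^*(1)$ persist until the end of the revolution. This proves (c).
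The total change of $h$ is $O^*(\sqrt\eps)$, hence at most $\eps^{1/3}$. Outside
$I$ we have $|h|\le1$ and $|\xi_1|\le|u|+|v|\le2\Lambda+\Lambda^2+1$, so
$|\dot\xi_2|\le5\Lambda^2$. Across $I$ the change of $\xi_2$ is $O^*(\sqrt\eps)$.
Its total change is thus at most $10\pi\Lambda^2+1\le32\Lambda^2$, which completes
the induction.

Step 1 improves the first inequality of \eqref{eq:boot}, and Steps 3, 4 and 6
improve the other two. So \eqref{eq:boot} holds throughout, and together with Step 1
it gives (a).
\end{proof}

\section{Computing with lenses}\label{sec:compute}

Lenses are invertible, so we need a reversible model of computation. For an integer
$M\ge4$, the \emph{type} $\tau(n)$ of $n\in\Z$ records which of the four numbers
$0,1,M-1,M$ equals $n$, and is $*$ if none does. The set $\mathcal T$ of the five
types does not depend on $M$. For $\n=(n_1,n_2)$ we put
$\tau(\n)=(\tau(n_1),\tau(n_2))$.

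\begin{definition}
A \emph{walker} consists of a finite set $E\subset\Z$ of states, a map
$d=(d_1,d_2):E\to\{-1,0,1\}^2$, and a permutation $\sigma_\tau$ of $E$ for each
$\tau\in\mathcal T^2$. A \emph{configuration} is a pair $(e,\n)\in E\times\Z^2$,
and $n_1,n_2$ are its \emph{counters}. For a given $M$, its successor is
$(e',\n')$, where
\[
\n'=\n+d(e),\qquad e'=\sigma_{\tau(\n')}(e).
\]
\end{definition}

\begin{lemma}\label{lem:walker}
For every deterministic Turing machine there is a walker, with $\pm1\in E$, that has
the following property. From an input and a number $S$ at least equal to its
length, one can compute in time polynomial in $S$ an integer $M=2^{O(S)}$ and a
configuration with counters in $[0,M]$. If the machine halts on the input within
space $S$, then after $O(M^2)$ steps the walker is in state $1$ if the machine
accepts and in state $-1$ if it rejects, and it stays in this state forever.
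\end{lemma}

\begin{proof}
\emph{An irreversible automaton.} We first use a deterministic finite automaton
with two counters in $[0,M]$, where $M=2^r$. It sees which counters equal $0$ or
$M$, and at each step it changes each counter by at most one.

Suppose that $n_1=n<M$ and $n_2=0$. Until $n_1=0$, the automaton repeatedly
decrements $n_1$ once and increments $n_2$ twice. If $n_2$ reaches $M$, it
remembers this and runs $n_2$ down to $0$ before going on. This happens at most
once, and exactly when the leading bit of the $r$-bit word $n$ is $1$. At the end,
$n_2=2n\bmod M$. The automaton adds a bit of its choice and moves $n_2$ back into
$n_1$. It thus controls a queue of $r$ bits.

We may assume that the machine has one tape, which we close into a circle of $S+5$
cells. Encode each cell by a block of bits, which also holds the machine's state if
the head is there. Keep three consecutive cells in the finite control and the others
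in the queue, so that $r=O(S)$. Repeatedly, if the head is on the middle cell,
perform its transition; then shift the three-cell window by one cell. When the
machine halts, the automaton empties both counters and enters a final state
$\omega_+$ or $\omega_-$, according to the answer. Transitions into a final state
are allowed only at $\n=(0,0)$, without moving. Let $\Omega$ be the set of states.
The automaton does not depend on $r$.

\emph{A tree.} Form a graph whose vertices are the pairs $(\omega,\n)$ with
$\omega$ not final and $\n\in\{0,\dots,M\}^2$, together with the pairs
$(\omega_\pm,(-i,0))$ for $i\ge0$. Its edges are the transitions of the automaton,
and the edges from $(\omega_\pm,(-i,0))$ to $(\omega_\pm,(-i-1,0))$, which form two
infinite rays. Each vertex has at most one successor. So if the machine halts, the
connected component of the initial vertex is one of the two rays, with a finite tree
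attached at its origin. This tree has at most $|\Omega|(M+1)^2$ edges.

\emph{The walk around the tree.} A \emph{dart} is an edge with a direction of
travel. Label it by the states at the two ends of the edge, the move of the
counters, and whether it goes forward or backward. Let $E$ be the finite set of all
possible labels. Let $d(e)$ be the displacement in the direction of travel, and
$\bar e$ the label of the reversed dart.

The darts leaving a vertex $(\omega,\n)$ have distinct labels. The set of these
labels depends only on $\omega$ and $\tau(\n)$, because the type of a counter tells
which neighbouring values are in range and which of them equal $0$ or $M$. For fixed
$\tau$, the sets belonging to different $\omega$ are disjoint. Order each set
cyclically. Let $\operatorname{next}_\tau$ be the permutation of $E$ that advances
along these cycles and fixes all other labels, and put
$\sigma_\tau(e)=\operatorname{next}_\tau(\bar e)$.

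On arriving at a vertex by one edge, this walker leaves by the next edge in the
cyclic order. On a finite tree, that rule visits all darts in a single cycle. Start
it on the forward dart of the initial vertex. It follows this cycle until, after at
most $2|\Omega|(M+1)^2$ steps, it takes the first edge of the ray. The later
vertices of the ray have degree two, so it then moves outward forever with a constant
label. Number the labels by distinct integers, giving $\pm1$ to the forward label of
the ray of $\omega_\pm$.
\end{proof}

A \emph{lens sum} is a function $\phi(x)=\sum_j\kappa_j/(x-a_j)$ of a complex
variable, with finitely many terms, $\kappa_j\in\Q$ and
$a_j\in\Q(\ii)\setminus\R$. The map $(u,v)\mapsto(u+\phi(v),v)$ is a composition of
inner lenses, one for each nonzero term. Likewise $(u,v)\mapsto(u,v+\phi(u))$ is a
composition of outer lenses. Both signs of strength are allowed here.

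\begin{lemma}\label{lem:interp}
Let $\Sigma\subset\Z$ be finite and $f:\Sigma\to\Z$. There is a lens sum $\phi$
such that $\phi(x)=f(s)+O(|x-s|^6)$ near each $s\in\Sigma$, and
$\phi(x)=O(|x|^{-6})$ near infinity.
\end{lemma}

\begin{proof}
Let $\psi_a(x)=1/(x-a)+1/(x-\bar a)$. The coefficient of $(x-s)^j$ in its expansion
at $s$ is $-2\re(a-s)^{-j-1}$. The coefficient of $x^{-j-1}$ in its expansion at
infinity is $2\re a^j$. For $s\in\Sigma$ and $0\le j\le5$, these numbers form a
rational vector, and it suffices to show that these vectors span the whole space.

If they do not, there is a nontrivial real combination $R(a)$ of the functions
$(a-s)^{-j-1}$ and $a^j$ whose real part vanishes on $\Q(\ii)\setminus\R$. By
continuity, $R$ vanishes on $\R\setminus\Sigma$. This contradicts the uniqueness of
partial fractions.
\end{proof}

Given a large integer $B$, we encode a configuration by
\[
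\code(e,\n)=(B^2e+n_1,\ B^2e+n_2)\in\C^2 .
\]

\begin{proposition}\label{prop:compile}
For every walker and every sufficiently large $G$, there is an integer $c$ such that
the following holds. Given integers $B\ge c$ and $4\le M\le B$, one can compute in
time polynomial in $\log B$ a sequence of $G$ attractive lenses, bounded by $B^c$,
whose first lens is inner and which has this property. Let $X$ be a configuration
with counters in $[-2B,2B]$, let $X'$ be its successor, and let
$\|P-\code(X)\|\le B^{-2}/2$. Then $P$ is $B^c$-safe for the sequence, and its
image $P'$ satisfies
\[
\|P'-\code(X')\|\le\|P-\code(X)\|+cB^{-4}.
\]
\end{proposition}

\begin{proof}
Implicit constants depend only on the walker and on $G$.

\emph{Six instructions.} Regard $u$ and $v$ as registers holding numbers $B^2s+n$,
with a label $s$ and a counter $|n|\le3B$. The labels are the elements of $E$,
$E\times\mathcal T$ and $E\times\mathcal T^2$. We identify them with the elements of
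a finite set of integers $\Sigma\supset E$. For $B>6$, the number $B^2s+n$
determines $s$ and $n$. An \emph{instruction} reads $(s,n)$ in one register and adds
\begin{equation}\label{eq:instr}
B^2f(s,\tau(n))+g(s)
\end{equation}
to the other, where $f$ and $g$ are integer tables independent of $B$ and $M$.

Let $X=(e,\n)$, $X'=(e',\n')$ and $\tau(\n')=(\tau_1,\tau_2)$. The following six
instructions lead from $\code(X)$ to $\code(X')$.
\[
\begin{array}{c|c|cc|cc}
&\text{modifies}&\text{label of }u&\text{counter}&\text{label of }v&\text{counter}\\
\hline
&&e&n_1&e&n_2\\
1&u&e&n_1'&e&n_2\\
2&v&e&n_1'&(e,\tau_1)&n_2'\\
3&u&(e',\tau_1,\tau_2)&n_1'&(e,\tau_1)&n_2'\\
4&v&(e',\tau_1,\tau_2)&n_1'&(e',\tau_1)&n_2'\\
5&u&e'&n_1'&(e',\tau_1)&n_2'\\
6&v&e'&n_1'&e'&n_2'
\end{array}
\]
In each line, the label and the counter type of the register being read determine
both the old and the new label of the other register. In line 4 this uses that
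$\sigma_{(\tau_1,\tau_2)}$ is a permutation. The changes of the counters in lines 1
and 2 depend only on $e$. So each line has the form \eqref{eq:instr}; unused table
entries are set to zero.

\emph{One instruction as a lens sum.} Lemma~\ref{lem:interp} gives lens sums
$\phi_1$ and $\phi_2$ for the functions $f(\cdot,*)$ and $g$ on $\Sigma$. Applied to
the set $\{0\}$, it also gives a lens sum $\beta$ with $\beta(x)=1+O(|x|^6)$ near
$0$ and $\beta(x)=O(|x|^{-6})$ near infinity. These are fixed once and for all.
Define
\begin{multline*}
\phi(x)=B^2\phi_1(x/B^2)+\phi_2(x/B^2)\\
+B^2\sum_{s'\in\Sigma}\ \sum_{n'\in\{0,1,M-1,M\}}
\big(f(s',\tau(n'))-f(s',*)\big)\,\beta\big(B(x-B^2s'-n')\big).
\end{multline*}
This is a lens sum. We do not merge its terms, so their number and their signs are
independent of $B$ and $M$. Its strengths and centres are $O(B^4)$. The distance of
its centres from the real axis is at least a constant times $1/B$.

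Let $|x-B^2s-n|\le B^{-2}$, with $s\in\Sigma$, $n\in\Z$ and $|n|\le3B$. Since
$|x/B^2-s|\le4/B$, the first two terms add up to $B^2f(s,*)+g(s)+O(B^{-4})$. If
$(s',n')=(s,n)$, the argument of $\beta$ has modulus at most $1/B$, so
$\beta=1+O(B^{-6})$. Otherwise it has modulus at least $B/2$, so $\beta=O(B^{-6})$.
Hence $\phi(x)$ equals \eqref{eq:instr} up to $O(B^{-4})$. For large $B$, moreover,
$x$ is at distance at least $B^{-2}$ from every centre.

\emph{The sequence.} Start with one or more inner lenses of strength $B^{-4}$ and
centre $\ii$; each of them moves $P$ by $O(B^{-4})$. Continue with the lenses of the
six instructions. Each instruction increases the distance to the ideal register
values by $O(B^{-4})$. This distance therefore stays below $B^{-2}$, and the estimate
above applies each time. The point $P$ is $B^{O(1)}$-safe for this sequence, and its
image satisfies the required bound.

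Finally, remove the repulsive lenses by Corollary~\ref{cor:attractive}, taking for
$\Lambda$ a fixed power of $B$ at least $B^4$, and $\eta=1/(2\Lambda)$. Then
$L=B^{O(1)}$, and the image moves by at most $B^{-4}$. The number of initial lenses is
chosen to make the total equal to $G$. All strengths and centres result from a bounded
number of rational operations on $B$ and $M$.
\end{proof}

\section{Our main result}\label{sec:main}

We begin with the detailed statement: a fixed number of bodies runs any given walker,
at the rate of one step every $N-2$ revolutions.

\begin{theorem}\label{th:sim}
For every walker and every sufficiently large $N=G+2$, there is an integer $c$ such
that the following holds. Let $B\ge c$ and $4\le M\le B$ be integers, and put
$\eps=B^{-c}$. Let $X_0$ be a configuration with counters in $[0,M]$, and let
$X_1,X_2,\dots$ be the run that starts from it. In time polynomial in $\log B$ one can
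compute rational masses and a rational initial state for a star, a probe and $G$
planets, such that every $\eps^3$-solution with $T'\le2\pi GB+4$ satisfies
conclusion \textnormal{(a)} of Proposition~\ref{prop:planets}, and
\[
\|(u,v)(t)-\code(X_i)\|\le B^{-2}\qquad
\text{for }0\le i\le B\text{ and }t\in[2\pi Gi,\,2\pi Gi+4]\cap[0,T'] .
\]
\end{theorem}

\begin{proof}
Take the lenses of Proposition~\ref{prop:compile}. Call its constant $c_1$, which we
may assume to be at least $3$, and let $\Lambda=B^{c_1}$. Choose $c$ so large that
Proposition~\ref{prop:planets} applies with $2\Lambda$ in place of $\Lambda$ and
$P=\code(X_0)$, and that for all $B\ge c$,
\[
GB<\Lambda,\qquad(2\Lambda)^{3G+1}\eps^{1/5}\le B^{-4},\qquad
(B+1)(c_1+1)B^{-4}\le B^{-2}/2 .
\]

Build the system of Section~\ref{sec:planets}. Round the masses of the planets
upward, and their positions and velocities, to rationals within $\eps^3$. This takes
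polynomial time: apart from elementary functions, it requires only $O(\log B)$ digits
of the solution of Kepler's equation for each $\hat\gamma_j$, and the eccentricities
are bounded away from $1$. An $\eps^3$-solution for the rounded data is an
$\eps^2$-solution in the sense of Proposition~\ref{prop:planets}.

The counters of $X_0,\dots,X_B$ lie in $[-2B,2B]$. We claim that for $i\le B$, as long
as the solution is defined, all points $P_k$ with $k<Gi$ are $2\Lambda$-safe for
$\ell_k$, and
\[
\|P_{Gi}-\code(X_i)\|\le(i+1)(c_1+1)B^{-4}.
\]
This holds for $i=0$. If it holds for $i$, then $P_{Gi}$ is $\Lambda$-safe for the
whole sequence by Proposition~\ref{prop:compile}. Apply alternately
Proposition~\ref{prop:planets}(c) and Lemma~\ref{lem:pseudo}, with $\nu=\eps^{1/5}$.
We find that $P_{Gi},\dots,P_{Gi+G-1}$ are $2\Lambda$-safe, and that $P_{Gi+G}$ is
within $B^{-4}$ of the image of $P_{Gi}$ under the sequence.
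Proposition~\ref{prop:compile} now gives the claim for $i+1$.

Thus Proposition~\ref{prop:planets} applies to every revolution that meets $[0,T']$,
which gives (a). Since $\ell_0$ is inner and $4<3\pi/2-\sqrt\eps$, part (b) extends the
estimate on $P_{Gi}$ to the interval $[2\pi Gi,2\pi Gi+4]$.
\end{proof}

The consequence for complexity is the following.

\begin{theorem}\label{th:main}
There is an integer $N_0$ such that $\Predict_N$ is PSPACE-complete, under
polynomial-time many-one reductions, for every $N\ge N_0$.
\end{theorem}

\begin{proof}
The upper bound is Lemma~\ref{lem:upper}. For the lower bound, fix a universal Turing
machine that simulates each machine with a constant-factor overhead in space. Take its
walker from Lemma~\ref{lem:walker}, and let $N_0$ be given by Theorem~\ref{th:sim}.

Consider an input on which the universal machine halts within space $S$, where $S$ is
at least the length of the input. Compute $M$ and $X_0$ by Lemma~\ref{lem:walker}.
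Choose a perfect square $B=2^{O(S)}$ larger than $c$, $M$ and the number of steps in
that lemma. Then $X_B$ is in state $\pm1$, according to the answer. Output the system
of Theorem~\ref{th:sim}, with the star as body $1$ and the probe as body $2$, together
with $\delta=\eps^3$ and a rational $T\in[2\pi GB,\,2\pi GB+1]$.

Conclusion (a) gives (P1). At time $T$, both $u$ and $v$ are within $3B$ of $\pm B^2$,
and
\[
z(T)=\eps\,(\re u\cos T+\re v\sin T),\qquad\cos T>\tfrac12,\qquad\sin T\ge0 .
\]
So $\pm z(T)\ge\eps$ for every $\delta$-solution. This gives (P2), with the sign of the
answer. The instance is computed in time polynomial in $S$, and for a language in
PSPACE we may take $S$ polynomial in the length of the input.
\end{proof}

With the masses and the inverse distances as additional variables, \eqref{eq:newton}
is one fixed polynomial system with integer coefficients. In the instances above, all
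its variables are bounded by $Y=\eps^{-2}$, and an error of $\eps/2$ is tolerable. This
yields a limit to any improvement of the algorithms of \cite{BGP12,PG16} on Newton's
equations.

\begin{corollary}
Let $N\ge N_0$. Unless $\mathrm P=\mathrm{PSPACE}$, no algorithm computes the solution
of \eqref{eq:newton} at time $T$ to within $e^{-\mu}$ in time polynomial in $\mu$,
$\log T$, $\log Y$ and the length of the rational data. Here $Y$ is a given bound on the
positions, velocities and inverse distances over $[0,T]$.
\end{corollary}

\section{Extension}\label{sec:ext}

In Theorem~\ref{th:main} the answer is a tiny displacement of the probe. One may suspect
that only the distant digits of the solution are hard to compute. This is not so: one
more body, which crosses the system once at high speed, makes the answer visible at the
scale of the orbits. Recall that at distance $1$ from the star, the circular speed is $1$
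and the escape speed is $\sqrt2$.

\begin{theorem}\label{th:eject}
Let $N\ge N_0+1$. Consider $N$-body data that satisfy \textnormal{(P1)}, in which body $1$
has mass $1$, and in which every $\delta$-solution has $|q_2-q_1|\in[0.99,1.01]$
throughout $[0,T]$. It is PSPACE-hard to distinguish the following two cases:
\begin{itemize}
\item every $\delta$-solution has $|\dot q_2(T)-\dot q_1(T)|>8$;
\item every $\delta$-solution has $|\dot q_2(T)-\dot q_1(T)|\in[0.99,1.01]$.
\end{itemize}
\end{theorem}

\begin{proof}
Take the system in the proof of Theorem~\ref{th:main}, with $N-1$ bodies. We may take $B$
larger than any given constant, and $o(1)$ refers to $B\to\infty$. Let $t_*$ be a rational
within $\eps^2$ of $2\pi GB+\pi$, and put
\[
T=t_*+\eps^2,\qquad\delta=\eps^3/2,\qquad b=\eps B^{3/2},\qquad V=\eps^{-7}.
\]
Add a visitor of mass $5bV$, whose initial state is that of the uniform motion
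\[
y(t)=\big(-1,\ V(t-t_*),\ -\eps B^2-b\big).
\]

Consider a $\delta$-solution, first up to time $t_*-\eps^2$. As long as the visitor is at
distance at least $\eps^{-5}/2$ from the other bodies, it accelerates them by at most
$20b\eps^3\le\delta$. They then form an $\eps^3$-solution of the original system, and stay
in a bounded region by Theorem~\ref{th:sim}. The visitor's own acceleration is $O(\eps^3)$,
so its state stays within $O(\eps^3B^2)\le\eps^2$ of that of $y$. The distance condition
therefore persists up to time $t_*-\eps^2$.

At that time $Z=-B^2+O(B)$ if the machine accepts, and $Z=B^2+O(B)$ if it rejects. The
distance from the probe to the line traced by $y$ is accordingly $(1+o(1))\,b$ or
$(2+o(1))\,b\sqrt B$. The star and the planets are at a distance from this line which is
bounded below. Indeed, the line $\{(-1,s,0):s\in\R\}$ misses the inner ellipse and meets the
outer one only at $(-1,0,0)$, and no planet is near that point because $\ell_0$ is inner. By
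Lemma~\ref{lem:sep}, the mutual distances of the original bodies are also bounded below.

On the remaining interval $|t-t_*|\le\eps^2$, argue as long as no velocity has changed by
more than $20$. Then the original bodies move by $O(\eps^2)=o(b)$, and the visitor stays
within $O(\eps^2)$ of $y(t)$. Let $b'$ be the distance from an original body to the line
traced by $y$. By Lemma~\ref{lem:flyby}, the integral of the norm of its acceleration is at
most $5\pi b/b'+o(1)<17$. For the visitor this integral is $o(1)$. So the bound $20$ is never
reached, and (P1) and the bound on $|q_2-q_1|$ hold.

The part of the flyby integral outside this interval contributes $O(b/(V\eps^2))=o(1)$. Hence
Lemma~\ref{lem:flyby} shows that the velocity of each original body changes by a vector of norm
$10b/b'+o(1)$. This is $10+o(1)$ for the probe if the machine accepts, and $o(1)$ in every
other case. Since the heliocentric speed of the probe was $1+o(1)$, the theorem follows.
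\end{proof}

Our construction needs many planets, masses that decrease with the memory, and close
encounters. We do not know whether prediction remains PSPACE-hard for three bodies, for fixed
masses, or for planets that stay a fixed distance apart.

\end{document}
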